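\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\def\l{\lambda}
\def\g{\gamma}
\def\d{\partial}
\def\vt{\vartheta}
\def\tr{\mathrm{tr}}
\def\R{\mathbb{R}}
\def\X{\mathcal{X}}
\def\V{\mathcal{V}}
\def\M{\mathcal{M}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}

\begin{document}
\title{Degenerating two-fold coverings and strong cosmic censorship
in Gowdy spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
The asymptotic velocities at the singularity of any smooth solution of the
hyperbolic Ernst equation are expressed, up to even integers, through the
monodromy of an ordinary differential equation built from the Cauchy data.
As a consequence, strong cosmic censorship is proved for vacuum Gowdy
spacetimes on $S^3$, $S^2\times S^1$ and lens spaces, for Einstein--Maxwell
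Gowdy spacetimes on $T^3$, and for toroidal vacuum Gowdy spacetimes of every
dimension. For the spherical topologies an exact relation between the big
bang and the big crunch is found.

\section{Introduction}

The Ernst equation for a matrix function $G(x,y)$,
\begin{equation}
((x-y)G_xG^{-1})_y+((x-y)G_yG^{-1})_x=0\;,
\label{ernst}
\end{equation}
has a linear system with a variable spectral parameter \cite{BZ,Maison}:
\begin{equation}
\Psi_x=\frac{G_xG^{-1}}{1-\g}\Psi\;,\qquad
\Psi_y=\frac{G_yG^{-1}}{1+\g}\Psi\;,\qquad
\Big(\frac{1+\g}{1-\g}\Big)^2=\frac{y-\l}{x-\l}\;.
\label{lin}
\end{equation}
Here $\g$ uniformizes the two-fold covering of the $\l$-sphere with branch
points $x$ and $y$. Kokotov and Korotkin \cite{KK} attached similar systems and
tau-functions to other coverings, and Shramchenko \cite{Shr} wrote them out in
genus one. In these works the branch points that serve as independent variables
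stay distinct. The present paper is about their collision, which in general
relativity is the big bang.

For complex conjugate $x,y$ equation (\ref{ernst}) describes stationary fields.
The main global question there, the equilibrium of several black holes, was
recently answered by Han, Khuri, Weinstein and Xiong \cite{HKWX}. For real $x,y$
it describes the closed cosmological models of Gowdy \cite{Gowdy}. Here the main
question is \emph{strong cosmic censorship}: is the maximal globally hyperbolic
development of generic data inextendible?

Global solvability of the equations was proved by Moncrief \cite{Mon} for the
spatial topology $T^3$ and by Chru\'sciel \cite{Chr} for $S^3$, $S^2\times S^1$
and lens spaces. For diagonal $G$ the equation is linear, and censorship was
proved by Chru\'sciel, Isenberg and Moncrief \cite{CIM}. For general $G$ the
limiting behavior can depend discontinuously on the point of the singularity;
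the discontinuities are known as spikes \cite{RW}. Ringstr\"om \cite{R1,R2}
proved censorship for vacuum metrics on $T^3$ by a detailed analysis of spikes.
To our knowledge the other topologies, the Einstein--Maxwell equations and
higher dimensions have remained open; see the review \cite{R3}. Special
families of solutions on the spherical manifolds were studied in
\cite{Stahl,HA}, and the polarized Einstein--Maxwell case was settled in
\cite{NR}.

We show that the linear system (\ref{lin}) settles these cases without any
analysis of spikes. Put $t=(x-y)/2$ and $\theta=(x+y)/2$. For a real $\l$ and a
fixed time $t>0$, let $M(\l)$ be the monodromy over $0\le\varphi\le2\pi$ of the
equation
\begin{equation}
\frac{d\Psi}{d\varphi}=\frac{it}{2}\big(G_t+e^{-i\varphi}G_\theta\big)G^{-1}\Psi\;,
\label{ode}
\end{equation}
where $G$ and its derivatives are evaluated at $(t,\l-t\cos\varphi)$. Thus
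$M(\l)$ is computed from the Cauchy data alone. We prove that for every smooth
positive definite $K\times K$ solution the eigenvalues of $tG_tG^{-1}$ have
limits $v_1(\l),\dots,v_K(\l)$ at the point $\theta=\l$ of the singularity
$t=0$, and that
\begin{equation}
\det\big(\mu-M(\l)\big)=\prod_{k=1}^K\big(\mu-e^{i\pi v_k(\l)}\big)\;.
\label{main}
\end{equation}
The \emph{velocities} $v_k$ jump at spikes, but the left hand side of
(\ref{main}) is smooth in $\l$. The curvature blows up wherever $M(\l)\neq I$.
The condition $M(\l)=I$ has codimension at least two, so a generic curve
$M(\l)$ avoids it.

The main result of the paper follows from this. \emph{Generic Gowdy spacetimes
have no extension with a $C^2$ metric in each of the following classes:}
\begin{itemize}
\item \emph{vacuum spacetimes on $S^3$, $S^2\times S^1$ or a lens space}
(Theorem \ref{thsph});
\item \emph{Einstein--Maxwell spacetimes on $T^3$} (Theorem \ref{thtor});
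\item \emph{vacuum spacetimes on $T^{n+1}$, for every $n\ge2$}
(Theorem \ref{thtor}).
\end{itemize}
Generic means a dense $G_\delta$ set in the first case and an open dense set in
the other two. The third case with $n=2$ is Ringstr\"om's censorship theorem, of
which we obtain a short new proof. In the first case we also show that the
velocities at the big crunch are those of the big bang at the antipodal points,
up to even integers (Theorem \ref{thcrunch}).

Several ingredients are known. Monodromy data of (\ref{lin}) are a standard
source of conserved quantities \cite{KS}, and the characteristic problem has
been reduced to a Riemann--Hilbert problem \cite{LM}. For diagonal $G$,
(\ref{main}) comes from a linear integral formula of the kind used in
\cite{Yur}. Monotone suprema over light cones are the basic tool of \cite{R1},
where the existence of the velocity is proved for $2\times2$ matrices. The use
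of Killing fields at the boundary of an extension comes from \cite{DR}. Hennig
and Ansorg \cite{HA} used the linear system to connect the two ends of an
$S^2\times S^1$ model with a Cauchy horizon. We have not seen the nonlinear
formula (\ref{main}) before.

In section \ref{s2} we prove (\ref{main}) and study how $M(\l)$ depends on the
data. In section \ref{s3} we use the tau-function to pass to the metric, and
treat the toroidal spacetimes. Section \ref{s4} deals with the spherical
topologies.

\section{Linear system on a degenerating covering}
\label{s2}

In this section $G$ is a smooth solution of (\ref{ernst}) with values in
positive definite Hermitian $K\times K$ matrices, defined on the triangle
\[
\Delta_\l=\{0<t\le t_0\;,\ |\theta-\l|\le t\}\;.
\]
In the variables $t,\theta$ the equation reads
$(tG_tG^{-1})_t=(tG_\theta G^{-1})_\theta$.

\subsection{Monodromy around the vanishing cycle}
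\label{s21}

Let $J=\frac12dG\,G^{-1}=J_xdx+J_ydy$. The connection $d-J$ preserves the
Hermitian product $a^*G^{-1}b$, and the components of $J$ are self-adjoint for
this product. We write $D=d-\mathrm{ad}\,J$ for the induced connection on
matrices and $|\cdot|$ for the induced Hilbert--Schmidt norm.

The identity $\d_xJ_y-\d_yJ_x=2[J_x,J_y]$ shows that $D_xJ_y=D_yJ_x$ and that
the curvature of $d-J$ is $-[J_x,J_y]\,dx\wedge dy$. Equation (\ref{ernst})
becomes
\begin{equation}
D_xJ_y=D_yJ_x=\frac{J_x-J_y}{4t}\;.
\label{DJ}
\end{equation}
With $\zeta=(1+\g)/(1-\g)$ the system (\ref{lin}) takes the form
\begin{equation}
d\Psi=\big(J+\zeta J_x\,dx+\zeta^{-1}J_y\,dy\big)\Psi\;.
\label{lax}
\end{equation}
It is flat by (\ref{DJ}), since
$\zeta_y=(\zeta^{-1})_x=(\zeta^{-1}-\zeta)/4t$.

On $\Delta_\l$ the point $\l$ lies on the cut $[y,x]$, so $|\g|=1$. Putting
$\g=e^{i\varphi}$ we get
\[
\theta=\l-t\cos\varphi\;,\qquad \zeta=i\cot(\varphi/2)\;.
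\]
The cylinder with coordinates $0<t\le t_0$, $\varphi\in\R/2\pi\mathbb Z$
consists of two copies of $\Delta_\l$ glued along their null sides. On this
cylinder the $\varphi$-component of (\ref{lax}) is equation (\ref{ode}), and the
$t$-component is
\begin{equation}
\frac{\d\Psi}{\d t}=\frac12\big(G_t-e^{-i\varphi}G_\theta\big)G^{-1}\Psi\;.
\label{odet}
\end{equation}

\begin{lemma}
\label{lmon}
The matrix $M(\l)$ is conjugate to a unitary matrix. Its conjugacy class does
not depend on $t$. This class is unchanged by the transformations
$G\mapsto AGA^*$ with constant $A$ and by dilations of $\Delta_\l$ about its
tip.
\end{lemma}

{\it Proof.} The coefficients of (\ref{ode}) and (\ref{odet}) are smooth on the
whole cylinder. The system is flat where $\sin\varphi\ne0$, hence everywhere.
So the monodromies around any two circles $t=\mathrm{const}$ are conjugate.

The coefficient of (\ref{ode}) equals
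$t\sin\varphi\,J_\theta+it(J_t+\cos\varphi\,J_\theta)$. The first term is the
pull-back of $J$ and the second is skew-adjoint, so $M(\l)$ preserves the
Hermitian product. Finally, $G\mapsto AGA^*$ conjugates (\ref{ode}) by $A$, and
dilations preserve it. $\Box$

\subsection{Estimates near the singularity}

Introduce the self-adjoint matrices
\[
W_\pm=t(G_t\pm G_\theta)G^{-1}\;,\qquad\text{that is,}\quad
W_+=4tJ_x\;,\quad W_-=-4tJ_y\;.
\]
Equations (\ref{DJ}) are equivalent to
\begin{equation}
t(D_t\mp D_\theta)W_\pm=\tfrac12(W_\pm-W_\mp)\;.
\label{W}
\end{equation}
Integrate along the characteristic $\theta\pm t=\mathrm{const}$, identifying
matrices by parallel transport. For $t<t_1$ this gives
\begin{equation}
W_\pm(t)=\Big(\frac t{t_1}\Big)^{1/2}W_\pm(t_1)
+\frac12\int_t^{t_1}\Big(\frac ts\Big)^{1/2}W_\mp(s)\frac{ds}s\;.
\label{avg}
\end{equation}
The weights on the right are positive and add up to $1$. Characteristics that
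start in $\Delta_\l$ stay there as $t$ increases. Let $m(t)$ be the maximum of
$|W_+|$ and $|W_-|$ over the section of $\Delta_\l$ at time $t$.

\begin{lemma}
\label{lest}
The function $m(t)$ is non-decreasing. For every $k$ the matrices
$Z^k_\pm=t^kD_\theta^kW_\pm$ are bounded in norm on $\Delta_\l$.
\end{lemma}

{\it Proof.} Suppose that the maximum $m^*$ of $m$ on $[t,t_1]$ is attained
before $t_1$. Then (\ref{avg}) gives $m^*\le\kappa m(t_1)+(1-\kappa)m^*$ with
$\kappa>0$. Hence $m^*\le m(t_1)$, which proves the first claim and the case
$k=0$.

We have $[D_t,D_\theta]=\mathrm{ad}\,[W_+,W_-]/8t^2$. Differentiating (\ref{W})
therefore gives
\[
t(D_t\mp D_\theta)Z^k_\pm=(k+\tfrac12)Z_\pm^k-\tfrac12Z^k_\mp+B^k_\pm\;,
\]
where $B^k_\pm$ is a cubic polynomial in the $Z^j_\pm$ with $j<k$. By induction
it is bounded. Let $\mu$ be the maximum of $|Z^k_\pm|$ over the part of
$\Delta_\l$ above a given positive time. Integration along characteristics
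yields $\mu\le C+\mu/(2k+1)$, with $C$ independent of that time. This bounds
$\mu$ for $k\ge1$. $\Box$

\medskip
\textbf{Remark.} For increasing $t$, (\ref{W}) bounds the growth of $|W_\pm|$
by a multiple of $t$. So first derivatives cannot blow up in either direction.
By the usual continuation criterion, smooth Cauchy data at $t=\mathrm{const}$
give a smooth solution on their whole domain of determinacy in $t>0$, and the
solution depends continuously on the data.

\subsection{Asymptotic velocities}

For a sequence $t_j\to0$ consider the rescaled solutions
\begin{equation}
G_j(t,\theta)=A_j\,G(t_jt,\l+t_j\theta)\,A_j^*\;,
\label{resc}
\end{equation}
where the constant matrices $A_j$ are chosen so that $G_j(1,0)=I$.

\begin{theorem}
\label{thvel}
The ordered eigenvalues of $tG_tG^{-1}$ converge as $t\to0$, uniformly in
$\Delta_\l$, to limits $v_1(\l),\dots,v_K(\l)$ that satisfy {\rm(\ref{main})}.
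Every sequence {\rm(\ref{resc})} has a subsequence that converges, with all
derivatives on compact subsets of $\{t>0,\ |\theta|\le t\}$, to $t^V$, where
$V$ is a constant Hermitian matrix with eigenvalues $v_k(\l)$. In particular,
$M(\l)=I$ if and only if all $v_k(\l)$ are even integers.
\end{theorem}

{\it Proof.} The bounds of Lemma \ref{lest} are invariant under (\ref{resc}).
The bound on $W_\pm$ shows that $G_j$ and $G_j^{-1}$ are uniformly bounded on
compact sets. The remaining bounds and (\ref{W}) then control all derivatives
of $G_j$. So a subsequence converges smoothly to a solution $G_\infty$. For this
solution the function $m(t)$ is constant, equal to the limit $m_0$ of the
original monotone function.

We claim that $W_+=W_-$ for $G_\infty$. On the section at any time $t$ there is
a point $P$ where one of the two norms, say $|W_+|$, equals $m_0$. By
(\ref{avg}), $W_+(P)$ is an average of vectors of norm at most $m_0$. Since the
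norm is strictly convex, all these vectors equal $W_+(P)$. Thus $W_+=W_-$ and
$|W_\pm|=m_0$ along the characteristic $x=\mathrm{const}$ going up from $P$.

Apply the same argument to $W_-$ at each point of this characteristic. We get
$W_+=W_-$ on the whole region $x\ge x(P)$, $y\le y(P)$. As $t\to0$ these regions
cover the open cone $|\theta|<t$, which proves the claim.

Hence $G_\infty$ does not depend on $\theta$. By the Ernst equation
$V=t\,\d_tG_\infty\,G_\infty^{-1}$ is constant, and $G_\infty=t^V$. For this
solution (\ref{ode}) reads $\Psi'=\frac i2V\Psi$, with monodromy $e^{i\pi V}$.
By Lemma \ref{lmon} the monodromy of each $G_j$ at $t=1$ is conjugate to
$M(\l)$. Therefore $e^{i\pi V}$ and $M(\l)$ have the same characteristic
polynomial.

It follows that the limit points of the ordered eigenvalues of
$tG_tG^{-1}(t,\l)$, as $t\to0$, lie in a discrete set. These eigenvalues are
bounded and continuous in $t$, so their set of limit points is connected. It is
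therefore a single point. The convergence is uniform because every limit
$G_\infty$ is independent of $\theta$. The last statement follows since $M(\l)$
is diagonalizable. $\Box$

\medskip
\textbf{Remark.} For $2\times2$ matrices with $\det G=t^2$ we have
$v_{1,2}=1\pm v$, where $v\ge0$ is the asymptotic velocity of \cite{R1}. Formula
(\ref{main}) becomes
\[
\cos\pi v(\l)=-\tfrac12\tr M(\l)\;.
\]
This agrees with the jump from $1-s$ to $1+s$ at the true spikes of \cite{RW}.

\subsection{Variation of the monodromy}

Fix a time $t=\varepsilon$ and smooth data $(G,G_t)$ at this time. Assume that
$G$ takes values in a submanifold $\X$ of the positive Hermitian matrices with
$\dim\X\ge2$. We keep $G$ fixed and replace $G_t$ by $G_t+H$, where $H(\theta)$
is tangent to $\X$ at $G(\theta)$. Let $\Lambda$ be a compact interval, and let
$\V$ be one of the following spaces of smooth fields $H$:
\begin{itemize}
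\item[(a)] all fields supported in a fixed compact interval whose interior
contains $[\l-\varepsilon,\l+\varepsilon]$ for every $\l\in\Lambda$;
\item[(b)] all fields with $H(\theta+2\pi)=BH(\theta)B^*$. Here we assume that
$\varepsilon=1$, that the constant matrix $B$ preserves $\X$, and that the data
have the same periodicity.
\end{itemize}
Let $\V_0\subset\V$ be defined by finitely many conditions
$\int l_\theta(H(\theta))\,d\theta=0$. Here $l_\theta$ are real linear forms,
continuous in $\theta$, and the integral is taken over the interval or over a
period.

\begin{lemma}
\label{lgen}
There are fields $H\in\V_0$, arbitrarily small in $C^\infty$, such that the data
$(G,G_t+H)$ have $M(\l)\neq I$ for all $\l\in\Lambda$.
\end{lemma}

{\it Proof.} Let $M(\l)=I$, and let $\Psi$ solve (\ref{ode}) with $\Psi(0)=I$.
The derivative of $M(\l)$ in the direction $H$ is
\[
\delta M(H)=\frac{i\varepsilon}2\int_0^{2\pi}
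\Psi^{-1}\,(HG^{-1})(\l-\varepsilon\cos\varphi)\,\Psi\,d\varphi\;.
\]
We concentrate $H$ at the endpoint $\theta_0=\l-\varepsilon$. Take a smooth
tangent field $H^0$ near $\theta_0$ and a bump function $\chi\ge0$ with
$\chi(0)>0$. Put
\[
H_\eta=c_\eta\,\chi\big((\theta-\theta_0)/\eta\big)H^0\;,\qquad
\frac\varepsilon2\int_0^{2\pi}c_\eta\,
\chi\big(\varepsilon(1-\cos\varphi)/\eta\big)\,d\varphi=1\;.
\]
In case (b) we extend $H_\eta$ by periodicity. For small $\eta$ its other bumps
miss $[\l-1,\l+1]$.

Since $\theta-\theta_0$ is quadratic in $\varphi$ near $0$ and $2\pi$, we have
$c_\eta=O(\eta^{-1/2})$. So the $L^1$ norm of $H_\eta$ in $\theta$ is
$O(\eta^{1/2})$. As $\Psi(0)=\Psi(2\pi)=I$,
\[
\delta M(H_\eta)\to i\,(H^0G^{-1})(\theta_0)\qquad\text{as }\eta\to0\;.
\]
The linear conditions fail for $H_\eta$ only by $O(\eta^{1/2})$. We correct this
by an element of size $O(\eta^{1/2})$ from a fixed finite-dimensional complement
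of $\V_0$ in $\V$. The limit of $\delta M$ does not change. The real vector
space $\delta M(\V_0)$ is finite-dimensional, hence closed, so its dimension is
at least $\dim\X\ge2$.

Thus there are two fields in $\V_0$ and a real linear map $\ell$ from matrices
to $\R^2$ such that $\ell\circ\delta M$ is invertible on the span of these
fields. The derivative of $\ell(M)$ on this span stays invertible for nearby
$\l$ and nearby data. Cover the compact set $\{\l\in\Lambda:M(\l)=I\}$ by
finitely many such neighborhoods, and let $H_1,\dots,H_N$ be all the chosen
fields.

Consider the data $(G,G_t+\sum s_iH_i)$ for small $s\in\R^N$. The pairs
$(\l,s)$ with $\l\in\Lambda$ and $M=I$ lie in finitely many submanifolds
$\ell(M-I)=0$ of $\R\times\R^N$, each of dimension $N-1$. Their projections to
$\R^N$ have measure zero, so almost every small $s$ has the required property.
$\Box$

\section{Relationship to the Einstein equations}
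\label{s3}

\subsection{Tau-function and the metric}

The tau-function of the two-fold covering \cite{KK,Shr} is defined by
\[
\d_x\log\tau=\frac{x-y}4\,\tr(G_xG^{-1})^2\;,\qquad
\d_y\log\tau=\frac{y-x}4\,\tr(G_yG^{-1})^2\;.
\]
These equations are compatible by (\ref{ernst}). In our notation they read
\begin{equation}
t(\d_t\pm\d_\theta)\log\tau=\tfrac14|W_\pm|^2\;.
\label{tau}
\end{equation}
In particular
\begin{equation}
\d_\theta\log\tau=\tfrac t2\,\tr(G_tG^{-1}G_\theta G^{-1})\;,
\label{mom}
\end{equation}
which is linear in $G_t$. We now recall the standard reductions of the field
equations.

\medskip
\textbf{Vacuum.} A toroidal Gowdy metric on $(0,\infty)\times S^1\times T^n$,
$n\ge2$, has the form
\begin{equation}
g=\Omega^2(-dt^2+d\theta^2)+G_{ij}\,dz^idz^j\;,\qquad\det G=t^2\;.
\label{metric}
\end{equation}
The coefficients depend on $(t,\theta)$ and are $2\pi$-periodic in $\theta$.
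For a null coordinate $a$ of the $(t,\theta)$-plane and $R=\sqrt{\det G}$, the
equation $\mathrm{Ric}(\d_a,\d_a)=0$ reads
\begin{equation}
(\log\Omega^2)_a(\log R)_a=(\log R)_{aa}+\tfrac14\tr(G_aG^{-1})^2\;.
\label{ray}
\end{equation}
The full vacuum equations are equivalent to (\ref{ernst}) together with
$\Omega^2=\tau/t$. The Cauchy data obey one global condition: the integral of
(\ref{mom}) over a period vanishes. Here $\X$ is the set of real positive
symmetric matrices of given determinant. It has dimension $n(n+1)/2-1\ge2$.

\medskip
\textbf{Einstein--Maxwell.} In this case the metric is
\begin{equation}
g=\Omega^2(-dt^2+d\theta^2)+f(dz^1+A\,dz^2)^2+t^2f^{-1}(dz^2)^2\;,
\label{metricEM}
\end{equation}
again with periodic coefficients. The Maxwell field $F$ is $T^2$-invariant, and
$F$ and $*F$ have zero flux through the orbits.

Let $\E$ and $\Phi$ be the Ernst potentials \cite{Ernst} of the Killing field
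$\xi=\d/\d z^1$. Thus $d\Phi=\iota_\xi(F+i*F)$ and
\[
f=\mathrm{Re}\,\E-|\Phi|^2\;,\qquad
d\E-2\bar\Phi\,d\Phi=df+i\varpi\;,\qquad
dA=\pm tf^{-2}*_2\varpi\;,
\]
where $\varpi$ is the twist form and $*_2$ is the Hodge star of the
$(t,\theta)$-plane. Following \cite{Mazur}, put
\[
G=\mathrm{diag}(-1,1,1)+2\nu\nu^*\;,\qquad
\nu=f^{-1/2}\Big(\frac{1+\E}2,\frac{1-\E}2,\Phi\Big)^{\!\top}.
\]
These positive matrices form a totally geodesic complex hyperbolic plane $\X$,
with metric
\begin{equation}
\tr(dG\,G^{-1})^2=2f^{-2}(df^2+\varpi^2)+8f^{-1}|d\Phi|^2\;.
\label{CH}
\end{equation}
The field equations are equivalent to (\ref{ernst}) for this $G$ together with
$\Omega^2=\tau/f$.

Changes of the integration constants in $\E,\Phi$ and rescalings of $\xi$ act by
$G\mapsto BGB^*$, and this action is transitive on $\X$. The potentials are
periodic up to a change of the integration constants. The Cauchy data obey two
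global conditions, the periodicity of $\tau$ and of $A$. Both are integral
conditions linear in $G_t$.

\subsection{Blow-up of the curvature}

Let $\K$ be the spectral radius of the curvature operator on $2$-forms plus
$|\mathrm{Ric}_{ab}\mathrm{Ric}^{ab}|^{1/2}$. This scalar invariant is
continuous for any $C^2$ metric.

\begin{theorem}
\label{thcurv}
Consider a vacuum solution {\rm(\ref{metric})} or an Einstein--Maxwell solution
{\rm(\ref{metricEM})} over $\Delta_\l$, and let $M(\l)\ne I$. Then $\K\ge c/t$
near the tip of $\Delta_\l$, with $c>0$. In the vacuum case the Kretschmann
scalar is at least $c/t^2$.
\end{theorem}

{\it Proof.} First we show that
\begin{equation}
t^2\Omega^2\le Ct\qquad\text{on }\Delta_\l\;.
\label{scale}
\end{equation}
In vacuum $t^2\Omega^2=t\tau$, and $\tau$ increases with $t$ by (\ref{tau}). In
the Einstein--Maxwell case put $u=t\d_t\log f$. Then (\ref{tau}) and (\ref{CH})
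give $t\d_t\log(t^2\Omega^2)\ge2+u^2/2-u>1$, and (\ref{scale}) follows again.

Now take any sequence $t_j\to0$. Divide the metric by
$t_j^2\Omega^2(t_j,\l)$, and $F$ by the square root of this number. Dilate
$(t,\theta)$ as in (\ref{resc}), and change the coordinates $z^i$ linearly so
that the metric equals the Minkowski metric at the point $(1,0)$. After a choice
of integration constants, the matrix of the new solution is $G_j$. The rescaled
fields are recovered from $G_j$ by algebraic operations and quadratures. By
Theorem \ref{thvel} a subsequence converges smoothly to a solution with
$G=t^V$.

In view of (\ref{scale}), it suffices to show that for every such limit the
invariant in question is positive on the section $t=1$.

{\it Vacuum.} The limit is the Kasner metric with exponents
\[
p_0=\frac{|V|^2-4}{|V|^2+4}\;,\qquad p_k=\frac{4v_k}{|V|^2+4}\;,\qquad
\sum_k v_k=2\;.
\]
Its Kretschmann scalar is a positive multiple of
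\[
\sum_ap_a^2(1-p_a)^2+\sum_{a<b}p_a^2p_b^2\;.
\]
This vanishes only if one exponent is $1$ and the others are $0$. Since
$p_0<1$, that would mean $(v_k)=(2,0,\dots,0)$, and hence $M(\l)=I$. So the
Kretschmann scalar is positive, and so is $\K$.

{\it Einstein--Maxwell.} The limiting potentials depend on $t$ only, and $V$ has
eigenvalues $v,0,-v$. Suppose that $\K=0$ at a point with $t=1$. The invariant
$\mathrm{Ric}_{ab}\mathrm{Ric}^{ab}$ is a non-zero multiple of
$|g(\nabla\Phi,\nabla\Phi)|^2$, so $\Phi_t=0$ at $t=1$. The geodesic $t^V$ is
then tangent to the totally geodesic surface $\Phi=\mathrm{const}$ and stays in
it. Hence the limit is a vacuum solution.

Let $w=w_1+iw_2$ be the value of $f_t+i\varpi(\d_t)$ at $t=1$, where $f=1$. By
(\ref{CH}), $|w|=v$. Use the orthonormal frame with $e_0=\d_t$, $e_1=\d_\theta$
and $e_2=\xi$. The shape operators of the orbit in the directions $e_0$ and
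$e_1$ are
\[
\chi_0=\frac12\begin{pmatrix}w_1&0\\0&2-w_1\end{pmatrix},\qquad
\chi_1=\pm\frac12\begin{pmatrix}0&w_2\\w_2&0\end{pmatrix}.
\]
The orbit and its normal bundle are flat. The Gauss and Ricci equations give
\[
R_{2323}=\det\chi_0-\det\chi_1=\tfrac14\mathrm{Re}\,\big(w(2-w)\big)\;,\qquad
R_{0123}=\pm\tfrac14\mathrm{Im}\,\big(w(2-w)\big)\;.
\]
The curvature operator commutes with the isometry $z^i\mapsto-z^i$, so it
preserves the span of $e_0\wedge e_1$ and $e_2\wedge e_3$. In vacuum it also
commutes with the Hodge star. Its eigenvalues on this span are therefore
$w(2-w)/4$ and its complex conjugate. Thus $\K=0$ forces $w=0$ or $w=2$. Then
$v\in\{0,2\}$ and $M(\l)=I$, a contradiction. $\Box$

\subsection{Cosmic censorship for toroidal spacetimes}
\label{s33}

A \emph{$C^2$ extension} of $(\M,g)$ is an isometric embedding onto a proper
open subset of a connected Lorentzian manifold with a $C^2$ metric. No field
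equations or symmetries are required of the extension. A globally hyperbolic
solution without such extensions is, in particular, the maximal globally
hyperbolic development of its data.

We use the following result of Sbierski \cite{Sb}. If a globally hyperbolic
$\M$ has an extension, then the extension has a chart $(s^0,s')$ with
$\d/\d s^0$ timelike, and a Lipschitz function $h(s')$, such that the points
with $s^0<h(s')$ lie in $\M$ and the graph of $h$ lies in $\d\M$. Fix a region
\[
\D=\{c\le s^0<h(s')\;,\ s'\in Q\}
\]
with compact closure in the chart, where $Q$ is a closed cube and $c<h$ on $Q$.
The \emph{vertical lines} $s'=\mathrm{const}$ are timelike curves in $\M$, and
they are inextendible in $\M$ as $s^0\to h(s')$.

A Killing field $\xi$ of $\M$ satisfies $\nabla\nabla\xi=\mathrm{Riem}*\xi$.
Along vertical lines this is a linear system for $(\xi,\nabla\xi)$ with bounded
coefficients. Hence, as in \cite{DR}, for a $C^2$ extension
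\begin{equation}
\xi,\ \d\xi,\ \d^2\xi\quad\text{are bounded on }\D\text{ in this chart.}
\label{kill}
\end{equation}

\begin{theorem}
\label{thtor}
Consider the vacuum solutions {\rm(\ref{metric})} for some $n\ge2$, or the
Einstein--Maxwell solutions {\rm(\ref{metricEM})}, with the $C^\infty$ topology
of the Cauchy data at $t=1$. The solutions with $M(\l)\ne I$ for all $\l$ form
an open and dense set. For each of them $\K\to\infty$ along every causal curve
that approaches $t=0$, and there is no $C^2$ extension.
\end{theorem}

{\it Proof.} The matrix $M(\l)$ depends continuously on $\l$ and on the data,
and its conjugacy class is periodic in $\l$. This gives openness. Density
follows from case (b) of Lemma \ref{lgen} with $\Lambda=[0,2\pi]$, where $\V_0$
is defined by the global conditions listed above. The perturbed data have global
solutions by the remark after Lemma \ref{lest}.

Along a causal curve $|d\theta|\le|dt|$. If $t\to0$, then $\theta$ has a limit
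$\l$ and the curve eventually lies in $\Delta_\l$. So $\K\to\infty$ by Theorem
\ref{thcurv}.

Suppose there is a $C^2$ extension. Along a vertical line either $t\to0$ or
$t\to\infty$. The first is impossible because $\K$ is bounded on $\D$. The second
is impossible because $t^2$ is the Gram determinant of the Killing fields, which
is bounded by (\ref{kill}). $\Box$

\section{Spacetimes of spherical topology}
\label{s4}

Let $\Sigma$ be $S^3$, $S^2\times S^1$ or a lens space, with its $T^2$-action
and orbit space $0\le\vt\le\pi$. A Gowdy spacetime on $\M=(0,\pi)\times\Sigma$
is a smooth $T^2$-invariant vacuum metric, with spacelike slices
$T=\mathrm{const}$, which away from the axes $\vt=0,\pi$ has the form
\begin{equation}
g=\Omega^2(-dT^2+d\vt^2)+G_{ij}\,dz^idz^j\;,\qquad
R=\sqrt{\det G}=\sin T\sin\vt\;.
\label{sph}
\end{equation}
Chru\'sciel \cite{Chr} showed that generic $T^2$-invariant vacuum data on
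$\Sigma$ lead to such metrics, up to a constant scale.

We use his global existence theorem \cite[Theorem 6.3]{Chr}: a smooth vacuum
metric of this form on a subinterval of times extends, in the same form, to all
$0<T<\pi$. By Cauchy stability the extension depends continuously on the data.
We give the set of Gowdy spacetimes the topology of $C^\infty$ convergence on
compact subsets of $\M$. It is a closed subset of the space of Lorentzian
metrics with spacelike slices, which is completely metrizable, so it is a Baire
space.

Put
\[
a=T+\vt\;,\qquad b=T-\vt\;,\qquad x=-\cos a\;,\qquad y=-\cos b\;.
\]
Then $t=R$ and $\theta=-\cos T\cos\vt$. Wherever $\sin a\,\sin b\neq0$, the
functions $x,y$ are null coordinates and $G$ solves (\ref{ernst}). In the
triangle $T<\vt<\pi-T$ adjacent to the big bang $T=0$, the metric has the form
(\ref{metric}) with $-1<y<x<1$ and a different conformal factor. The same holds
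near the big crunch $T=\pi$. So Theorems \ref{thvel} and \ref{thcurv} apply at
all points of these two boundaries except the \emph{poles} $\vt=0,\pi$.

\subsection{Relation between the big bang and the big crunch}

\begin{theorem}
\label{thcrunch}
For every Gowdy spacetime {\rm(\ref{sph})} and every $0<\alpha<\pi$, the
monodromy at the point $(T,\vt)=(0,\alpha)$ is conjugate to the monodromy at
$(\pi,\pi-\alpha)$. If the velocities are written as $1\pm v$, then
\[
\cos\pi v_{\rm bang}(\alpha)=\cos\pi v_{\rm crunch}(\pi-\alpha)\;.
\]
\end{theorem}

{\it Proof.} Let $\l=-\cos\alpha$. The region $y\le\l\le x$ is the rectangle
\[
\alpha\le a\le2\pi-\alpha\;,\qquad|b|\le\alpha\;.
\]
Two of its vertices are the points in the statement, and the other two lie on
the axes. Glue two copies of the rectangle along the open sides, with opposite
signs of $\zeta$. The result is a sphere with four punctures.

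On this surface consider (\ref{lax}), written with $J_a\,da$ and $J_b\,db$ in
place of $J_x\,dx$ and $J_y\,dy$. It is smooth in the interior of each copy. It
is also smooth across the sides: on a side $x=\l$ the forms $\zeta\,da$ and
$\zeta^{-1}db$ are smooth in the coordinates $(\pm\sqrt{x-\l},\,b)$, and the
sides $y=\l$ are similar. The connection is flat on a dense set, hence
everywhere. Near each puncture it is the connection of section \ref{s21}.

At a vertex on an axis, say $\vt=0$, choose the Killing fields so that the first
one vanishes on the axis. Smoothness of $g$ implies that $G_{11}$, $G_{12}$ and
$G_{22}$ are smooth even functions of $\vt$, the first two of order $\vt^2$.
Near the vertex $t\d_t=O(\vt)\d_\vt+O(\vt^2)\d_T$, so $tG_t=O(\vt^2)$. Hence
$\det(tG_tG^{-1})\to0$, while the trace equals $2$. Theorem \ref{thvel} concerns
equation (\ref{ernst}) only, so it applies here although $t$ is spacelike. The
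velocities are $(2,0)$, and the monodromy is trivial.

The monodromies around the two remaining punctures are therefore mutually
inverse, up to conjugation and orientation. They are diagonalizable $2\times2$
matrices of determinant $1$, and such a matrix is conjugate to its inverse.
$\Box$

\medskip
\textbf{Remark.} In the Schwarzschild interior $v=1$ at the horizon and $v=3$ at
the singularity, so the shift by an even integer does occur.

\subsection{Behavior at the poles}

The next lemma shows that the boundary of an extension cannot be concentrated
at a pole. It needs no genericity assumption.

\begin{lemma}
\label{lpole}
Suppose that a spacetime {\rm(\ref{sph})} has a $C^2$ extension, and let $\D$ be
as in section {\rm\ref{s33}}. Then some vertical line of $\D$ ends at a point of
the big bang or the big crunch with $0<\vt<\pi$.
\end{lemma}

{\it Proof.} By the symmetry $T\mapsto\pi-T$ we may assume that $T\to0$ along
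the vertical lines. On each line $\vt$ has a limit $\alpha(s')$, and
$|\vt-\alpha(s')|\le T$. This inequality shows that $\alpha$ is continuous in
$s'$. If the lemma fails, then $\alpha$ is constant, say $\alpha=0$. After
shrinking $\D$ we have
\begin{equation}
\vt\le T\le\pi/4\qquad\text{on }\D\;.
\label{corner}
\end{equation}
Put $r=h(s')-s^0$. Let $\sigma=R^2$ be the Gram determinant of the Killing
fields $\xi_1,\xi_2$. By (\ref{kill}), $\sigma$ has bounded derivatives up to
order two. So along each vertical line $\xi_1,\xi_2$ and $d\sigma$ have limits
as $r\to0$, and $\sigma\to0$.

{\it Step 1: $\d\sigma/\d s^0\to0$ along every vertical line.} Suppose this
fails on some line. Then $\sigma\ge cr$ near its end, with $c>0$. The equation
$R_{ab}=0$ is equivalent to $\Box_g\log\sigma=0$, that is, to
\[
\sigma\,\Box_g\sigma=g(\nabla\sigma,\nabla\sigma)\;.
\]
So the limit of $\nabla\sigma$ is a non-zero null vector. The limits of
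$\xi_1,\xi_2$ are orthogonal to it and have a degenerate Gram matrix. Therefore
they are either linearly dependent or span a plane containing this null vector.

In both cases the $3$-form $\beta=\xi_1^\flat\wedge\xi_2^\flat\wedge d\sigma$
tends to zero. Its derivatives are bounded, so $\beta=O(r)$ on the line. Since
$d\theta=\pm *_2dR$, we have
\[
d\theta=\pm\frac{*\beta}{2\sigma}\;.
\]
Thus $d\theta$ is bounded along the line. As $\theta\to-1$, this gives
$1+\theta=O(r)$. But
\[
1+\theta=1-\cos T\cos\vt\ \ge\ \sin T\sin\vt=\sqrt\sigma\ \ge\ \sqrt{cr}\;,
\]
which is a contradiction.

{\it Step 2.} By Step 1 and Taylor's formula, $R\le Cr$ on $\D$. Hence
\begin{equation}
\int_\D R^{-1}\,d\mathrm{vol}_g=\infty\;.
\label{inf}
\end{equation}
We show that this integral is finite. We have
$d\mathrm{vol}_g=\Omega^2R\,dT\,d\vt\,dz^1dz^2$, and the orbits are compact. By
(\ref{corner}) it suffices to bound $\iint\Omega^2\,da\,db$ over the region
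$0\le b\le\pi/4$, $b<a\le\pi/2$.

In this region $R_a>0$. We also have
\[
\tr(G_aG^{-1})^2\ge\tfrac12(\tr\,G_aG^{-1})^2=2(\log R)_a^2\;.
\]
So (\ref{ray}) shows that $\Omega^2/(\sqrt R)_a$ is non-decreasing in $a$. This
ratio is bounded on the compact segment $a=\pi/2$, $0\le b\le\pi/4$. Therefore
$\Omega^2\le C(\sqrt R)_a$ in the whole region, and
\[
\iint\Omega^2\,da\,db\le C\int_0^{\pi/4}\sqrt{R}\,\Big|_{a=\pi/2}\,db<\infty\;.
\]
This contradicts (\ref{inf}). $\Box$

\subsection{Cosmic censorship}

\begin{theorem}
\label{thsph}
Let $\Sigma$ be $S^3$, $S^2\times S^1$ or a lens space. The Gowdy spacetimes
{\rm(\ref{sph})} with $M(\l)\neq I$ at the big bang for all $-1<\l<1$ form a
dense $G_\delta$ set. For each of them the Kretschmann scalar tends to infinity
along every causal curve that ends at a point of the big bang or the big crunch
other than a pole, and there is no $C^2$ extension.
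\end{theorem}

{\it Proof.} For $k\ge2$ let $\mathcal O_k$ be the set of solutions with
$M(\l)\ne I$ on the interval $\Lambda=\{|\l|\le1-1/k\}$. For small $\varepsilon$
these monodromies are computed on the compact segment
\[
t=\varepsilon\;,\qquad|\theta|\le1-\frac1{2k}
\]
of the triangle adjacent to the big bang. So $\mathcal O_k$ is open.

To prove density, choose $\delta>0$ and then $\varepsilon$ so small that this
segment lies in the region $T<\delta/4$, $\delta\le\vt\le\pi-\delta$. Apply case
(a) of Lemma \ref{lgen} on the segment, with the single condition that the
integral of (\ref{mom}) is unchanged.

For $T\le\delta/4$ the domain of influence of the segment stays inside the
triangle and away from the axes. There we solve (\ref{ernst}) and (\ref{tau})
with the perturbed data. By the integral condition, $\tau$ can be chosen equal
to the old tau-function on both sides of the domain of influence. We obtain a
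smooth vacuum metric (\ref{sph}) for $0<T\le\delta/4$ that coincides with the
given one near the axes. By Chru\'sciel's theorem it extends to $0<T<\pi$. It
belongs to $\mathcal O_k$, and it tends to the given metric as the perturbation
tends to zero.

By Baire's theorem $\bigcap_k\mathcal O_k$ is dense. For a solution in this set,
Theorem \ref{thcrunch} shows that $M(\l)\ne I$ at the big crunch as well. The
statement about curvature now follows from Theorem \ref{thcurv}. If there were a
$C^2$ extension, Lemma \ref{lpole} would give a vertical line along which the
Kretschmann scalar is unbounded. This is impossible, since the closure of $\D$
is compact. $\Box$

\medskip
\textbf{Remark.} We do not determine the behavior of the curvature at the poles,
and we do not claim that the set in Theorem \ref{thsph} is open. Formula
(\ref{main}) also leaves the even integer shifts of the velocities undetermined.
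In particular, it does not give the finiteness of the number of spikes for
generic data, which Ringstr\"om \cite{R2} proved for vacuum metrics on $T^3$.

\end{document}
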